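# Isospectral metrics on the three-sphere and isospectral deformations of $S^3\times S^3$

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that every compact connected manifold of dimension at least three with an effective action of a two-dimensional torus carries two Riemannian metrics which are isospectral, but not locally isometric. This applies to $S^3$ and $S^4$, and it lowers from five to three the least dimension in which simply connected closed isospectral manifolds are known. The metrics are not invariant under the torus; their Laplacians are intertwined by a Fourier multiplier. We also construct continuous isospectral families of metrics on every compact, simply connected Lie group of rank at least two, in particular on the six-dimensional manifold $S^3\times S^3$. The minimum of the scalar curvature is strictly monotone along these families.

## Introduction

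Two closed Riemannian manifolds are called isospectral if their Laplace operators on functions have the same eigenvalues with the same multiplicities. The classical nonisometric examples, such as those in [Mi], [Vi], [GW], and [Su], are quotients of a common Riemannian covering. They are therefore locally isometric, and they cannot be simply connected.

C. Gordon [Go1] removed the first of these restrictions by a method based on isometric torus actions. Building on this method and on the examples in [GGSWW], D. Schueth removed the second. The main theorem of [Sch1] provides continuous isospectral families of metrics on $S^n\times S$, where $n\ge4$ and $S$ is any compact, simply connected Lie group of rank at least two; the set of critical values of the scalar curvature changes along these families. The smallest such manifold is $S^4\times S^3\times S^3$, of dimension ten.

Several improvements followed. Isospectral deformations of left invariant metrics were found on $\mathrm{Spin}(n)$ for $n\ge8$ and on $\mathrm{SU}(n)$ for $n\ge6$ in [Sch2], and on $\mathrm{Sp}(n)$ for $n\ge4$ in [Pr]. Z. Szabó [Sz] and Gordon [Go2] gave the first isospectral metrics on spheres, Gordon's being continuous families on $S^n$ for $n\ge8$. Schueth [Sch3] then obtained pairs on $S^5$ and on the ball $B^6$, and continuous families on $S^7$.

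To our knowledge, the lowest dimensions reached for simply connected closed manifolds have since remained five for pairs and seven for continuous families. For closed isospectral manifolds which are not locally isometric, the lowest dimension has been four, attained on $S^2\times T^2$ in [Sch2]. Whether the spectrum determines the local geometry in dimensions two and three is posed as a problem in [LSS].

We improve all three bounds. Throughout the paper, $T$ is a two-dimensional torus.

MAIN THEOREM. (A) *Let $M$ be a compact connected manifold of dimension at least three on which $T$ acts smoothly and effectively. Then $M$ carries two smooth Riemannian metrics which are isospectral, but not locally isometric. If $M$ has a boundary, they are both Dirichlet and Neumann isospectral. In particular, such pairs exist on $S^n$ for every $n\ge3$.*

(B) *Let $S$ be a compact, simply connected Lie group of rank at least two, and let $X$ be any closed connected manifold, possibly a point. Then $X\times S$ carries a continuous family of isospectral metrics $g_\tau$, $\tau\in[0,\pi/2]$, for which the minimum of the scalar curvature is strictly decreasing in $\tau$. Thus no two of these metrics are locally isometric. The same holds on every closed connected manifold with a smooth action of $\mathrm{SU}(2)\times T$ which has a free orbit.*

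Part (A) also covers $\mathbb{CP}^2$, $S^2\times S^2$, the three-dimensional lens spaces, and the balls $B^n$ with $n\ge4$. On spheres, the metrics can be chosen round outside an arbitrarily thin neighborhood of a two-dimensional torus. Part (B) contains the main theorem of [Sch1] and shows that the sphere factor there can be omitted altogether. On $S^3\times S^3$ we give in addition explicit real analytic families arbitrarily close to the standard metric.

The proof of (A) differs from the torus method in that the metrics are not $T$-invariant. We perturb an invariant metric by a single Fourier mode, chosen so that the volume element does not change. The Laplacian then becomes tridiagonal with respect to the Fourier decomposition. It is a classical fact that the phases of the off-diagonal entries of a Jacobi matrix can be altered by a diagonal unitary matrix. We use this fact to reflect the perturbation while leaving the invariant metric fixed.

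The isospectrality in (B) is an application of Gordon's method, in the form given in [Sch3, Theorem 1.6]. What is new there is the choice of data: pencils of quaternions replace the pencils of matrices used in [Sch1] and [Sch3], so that the group $\mathrm{SU}(2)$ suffices to conjugate them.

Section one contains notation and a variational criterion for isospectrality. The pairs are constructed in Section two, and Section three shows how to make them locally nonisometric. In Section four we construct the continuous families and compute their scalar curvature. Section five deals with Lie groups and with the explicit example on $S^3\times S^3$.

## 1. Preliminaries

1.1 *Definition.* Let $M$ be a compact connected manifold, possibly with boundary. For a metric $g$ and a smooth complex valued function $f$ on $M$, let
$$E_g(f):=\int_M|df|_g^2\,d\mathrm{vol}_g .$$
Two metrics on $M$ are *isospectral* if their Laplacians on functions have the same spectrum, counted with multiplicities. If $\partial M\ne\emptyset$, we require this for both Dirichlet and Neumann conditions. Two Riemannian manifolds are *locally isometric* if each point of either one has a neighborhood isometric to an open subset of the other.

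1.2 *Notation.* Write $T=\mathbb R^2/2\pi\mathbb Z^2$, and suppose that $T$ acts smoothly on $M$. For $\mu\in\mathbb Z^2$ let
$$\mathcal H_\mu:=\{f\in C^\infty(M,\mathbb C)\mid f(z\cdot p)=e^{i\langle\mu,z\rangle}f(p)\ \text{ for all } z\in T,\ p\in M\}.$$
Let $\mathcal F$ be the algebraic direct sum of the $\mathcal H_\mu$, and let $\mathcal F_0$ consist of the elements of $\mathcal F$ which vanish on $\partial M$. The spaces $\mathcal H_\mu$ are mutually orthogonal with respect to every $T$-invariant hermitian form on $\mathcal F$.

The following criterion is the variational argument used in the proof of [Sch3, Theorem 1.4]. Note that it does not require the metrics to be invariant.

1.3 PROPOSITION. *Let $g,g'$ be metrics on $M$ with the same volume element. Suppose that $U:\mathcal F\to\mathcal F$ is a linear bijection with $U\mathcal F_0=\mathcal F_0$ which preserves the $L^2$-norm and satisfies $E_{g'}(Uf)=E_g(f)$ for all $f\in\mathcal F$. Then $g$ and $g'$ are isospectral.*

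*Proof.* The Fejér means of a smooth function with respect to the $T$-action converge to it in $C^1$, and they vanish on $\partial M$ if the function does. Hence $\mathcal F$ is dense in the Sobolev space $H^1(M)$, and $\mathcal F_0$ is dense in $H^1_0(M)$. By the minimax principle, the $l$-th eigenvalue of $g$ is therefore
$$\inf_V\ \max_{0\ne f\in V}\ E_g(f)/\|f\|_{L^2}^2 ,$$
where $V$ runs through the $l$-dimensional subspaces of $\mathcal F$, or of $\mathcal F_0$ in the Dirichlet case. The map $U$ identifies this expression with the one for $g'$. □

1.4 *Tubes.* Let a compact connected Lie group $G$ act smoothly on $M$, and let $O$ be a free orbit in the interior of $M$. By the slice theorem [Br], every neighborhood of $O$ contains an invariant open set which is equivariantly diffeomorphic to $D\times G$. Here
$$D=\{y\in\mathbb R^d\mid |y|<2\},\qquad d=\dim M-\dim G,$$
the group acts by left translations, and $O=\{y=0\}$. We call such a set a *tube*. Using an invariant cutoff function, any invariant metric can be changed inside the tube so that on $\{|y|\le1\}$ it is the product of $|dy|^2$ with a prescribed left invariant metric on $G$.

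If $G=T$ acts effectively, then free orbits exist. Indeed, the principal isotropy group is central, so it fixes a dense set of points and must be trivial.

## 2. The isospectral pairs

In this section and the next, $T$ acts effectively on $M$, and $d=\dim M-2\ge1$. We fix a tube $D\times T$ with coordinates $(y,\theta,t)$ and put $u:=\theta+it$.

2.1 *Definition.* For $\zeta\in\mathbb C$ let
$$h_\zeta:=\sqrt{1+|\zeta|^2}\;|du|^2-\mathrm{Re}(\zeta\,d\bar u^2).$$
Thus $h_0=d\theta^2+dt^2$. The matrix of $h_\zeta$ is $\sqrt{1+|\zeta|^2}\,I-Q$, where
$$Q=\begin{pmatrix}\mathrm{Re}\,\zeta&\mathrm{Im}\,\zeta\\ \mathrm{Im}\,\zeta&-\mathrm{Re}\,\zeta\end{pmatrix},\qquad Q^2=|\zeta|^2I .$$
So $h_\zeta$ is positive definite and has determinant one, and its inverse has the matrix $\sqrt{1+|\zeta|^2}\,I+Q$. With $\partial_\pm:=\partial_\theta\pm i\partial_t$, it follows that every complex valued function $f$ on $T$ satisfies
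$$\tag{1}|df|^2_{h_\zeta}=\sqrt{1+|\zeta|^2}\,\big(|\partial_\theta f|^2+|\partial_tf|^2\big)+\mathrm{Re}\big(\zeta\,\partial_-f\,\overline{\partial_+f}\big).$$
Below, $\zeta$ will be a function on the tube.

2.2 THEOREM. *Let $g_0$ be a $T$-invariant metric on $M$, and let $a\in C_c^\infty(D,\mathbb C)$ and $w\in C^\infty(D,\mathbb R)$. Assume that*
$$g_0=|dy|^2+e^{2w(y)}h_0\quad\text{at all points }(y,\theta,t)\text{ with }a(y)\ne0 .$$
*Put $\zeta^+:=a(y)e^{i\theta}$ and $\zeta^-:=\overline{a(y)}\,e^{-i\theta}$. Define*
$$g^\pm:=g_0+e^{2w}(h_{\zeta^\pm}-h_0)$$
*on the tube, and $g^\pm:=g_0$ elsewhere. Then $g^+$ and $g^-$ are isospectral Riemannian metrics on $M$.*

*Proof.* The tensors $g^\pm$ are smooth. They equal $|dy|^2+e^{2w}h_{\zeta^\pm}$ where $a\ne0$, and $g_0$ at all other points. Hence they are Riemannian metrics with the same volume element as $g_0$. Where $a\ne0$, this volume element is $e^{2w}dy\,d\theta\,dt$. By (1) we obtain $E_{g^\pm}=E^0+R^\pm$, where
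$$\begin{aligned}
E^0(f)&:=E_{g_0}(f)+\int_{D\times T}\big(\sqrt{1+|a|^2}-1\big)\big(|\partial_\theta f|^2+|\partial_tf|^2\big)\,dy\,d\theta\,dt,\\
R^+(f)&:=\mathrm{Re}\int_{D\times T}a\,e^{i\theta}\,\partial_-f\;\overline{\partial_+f}\;dy\,d\theta\,dt,\\
R^-(f)&:=\mathrm{Re}\int_{D\times T}a\,e^{i\theta}\,\partial_+f\;\overline{\partial_-f}\;dy\,d\theta\,dt .
\end{aligned}$$
In the last line we have replaced the integrand by its complex conjugate.

Let $f=\sum f_{k,m}\in\mathcal F$ with $f_{k,m}\in\mathcal H_{(k,m)}$. On the tube we have $f_{k,m}=F_{k,m}(y)e^{i(k\theta+mt)}$, and therefore $\partial_\pm f_{k,m}=i(k\pm im)f_{k,m}$. Put
$$\pi_{k,m}:=(k-im)(k+1-im),\qquad I_{k,m}(f):=4\pi^2\int_D a\,F_{k,m}\,\overline{F_{k+1,m}}\,dy .$$
Integrating over $T$ gives
$$\tag{2}R^+(f)=\mathrm{Re}\sum_{k,m}\pi_{k,m}\,I_{k,m}(f),\qquad R^-(f)=\mathrm{Re}\sum_{k,m}\overline{\pi_{k,m}}\,I_{k,m}(f).$$

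We now choose numbers $c_{k,m}$ of modulus one such that
$$\tag{3}\overline{\pi_{k,m}}\;c_{k,m}\,\overline{c_{k+1,m}}=\pi_{k,m}\qquad\text{for all }k,m\in\mathbb Z .$$
For $m=0$ the numbers $\pi_{k,0}$ are real, and we take $c_{k,0}:=1$. For $m\ne0$ no $\pi_{k,m}$ vanishes. In this case we set $c_{0,m}:=1$ and solve the recursion
$$c_{k+1,m}=c_{k,m}\,\overline{\pi_{k,m}}/\pi_{k,m}$$
in both directions.

Define $Uf:=\sum c_{k,m}f_{k,m}$ on all of $M$. This is a linear bijection of $\mathcal F$ which maps $\mathcal F_0$ onto itself. By 1.2 it preserves every $T$-invariant hermitian form, in particular the $L^2$-norm and $E^0$. Since $I_{k,m}(Uf)=c_{k,m}\overline{c_{k+1,m}}\,I_{k,m}(f)$, equations (2) and (3) give $R^-(Uf)=R^+(f)$. Thus $E_{g^-}(Uf)=E_{g^+}(f)$, and Proposition 1.3 applies. □

2.3 *Remarks.* (i) The reflection $t\mapsto-t$ interchanges $h_{\zeta^+}$ and $h_{\zeta^-}$. If it extends to an isometry of $(M,g_0)$, then $g^+$ and $g^-$ are isometric. The point of the theorem is that $g_0$ need not have any symmetry other than $T$.

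(ii) For $m\ne0$ and $z=k+im$, another solution of (3) is $\Gamma(z)\Gamma(z+1)/\Gamma(\bar z)\Gamma(\bar z+1)$. Multipliers of this kind are familiar from the intertwining operators between principal series representations of $\mathrm{SL}(2,\mathbb R)$.

## 3. Scalar curvature and local nonisometry

We now choose the data in Theorem 2.2 so that the orbit $O=\{y=0\}$ is singled out by the scalar curvature. An isometry must then respect the product coordinates near $O$, and only a few possibilities remain to be excluded.

Let $g_*$ be a $T$-invariant metric on $M$. By 1.4 we may assume that $g_*=|dy|^2+h_0$ on $\{|y|\le1\}$. A function on $D$ is called *radial* if it depends only on $|y|$.

3.1 LEMMA. *There is a smooth radial function $w$, compactly supported in $\{|y|<1\}$, with the following property. Let $g_1$ equal $|dy|^2+e^{2w}h_0$ on $\{|y|\le1\}$ and $g_*$ elsewhere. Then $\mathrm{scal}^{g_1}$ takes a constant value $s_0$ on $O$, satisfies*
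$$\mathrm{scal}^{g_1}\le s_0-4|y|^2\quad\text{on }\{|y|\le1\},$$
*and is smaller than $s_0$ on the rest of $M$.*

*Proof.* Choose a smooth radial function $\psi$ on $\mathbb R^d$, compactly supported in the open unit ball, such that $\psi(0)=1$, $\int\psi=0$, and $\psi\le1-|y|^2$ on that ball. Regarding $\psi$ as a function of the radius, put
$$w_1(y):=\int_{|y|}^\infty r^{1-d}\int_0^r\psi(s)s^{d-1}\,ds\,dr .$$
This function is smooth, radial, and compactly supported in the open unit ball, and $-\sum_\nu\partial_\nu^2w_1=\psi$. For $0<\delta<1$ let $w(y):=\delta\,w_1(y/\delta)$. The formula for the scalar curvature of a warped product with flat two-dimensional fiber gives
$$\mathrm{scal}^{g_1}=-4\sum_\nu\partial_\nu^2w-6|\nabla w|^2=\tfrac4\delta\,\psi(y/\delta)-6\,|\nabla w_1|^2(y/\delta)$$
on $\{|y|\le1\}$. This equals $s_0:=4/\delta$ at $y=0$. It is at most $s_0(1-|y|^2/\delta^2)$ for $|y|\le\delta$, and it vanishes for $\delta\le|y|\le1$. The asserted inequality follows. Finally, choose $\delta$ so small that $s_0>\max\mathrm{scal}^{g_*}$. □

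3.2 *Definition.* Let $\varphi\ne0$ be a smooth real function on $\mathbb R$ with compact support in $(\frac12,1)$, and put $\varphi_l(y):=e^{-l^2}\varphi(2^l|y|)$. The supports of the $\varphi_l$ lie in pairwise disjoint shells. For $\varepsilon>0$ let
$$a:=\varepsilon\sum_{l\ge1}(\varphi_{4l}+i\varphi_{4l+1}),\qquad b:=\varepsilon\sum_{l\ge1}(\varphi_{4l+2}+i\varphi_{4l+3}).$$
Both series converge in $C^\infty$. The functions $a$ and $b$ are radial, vanish to infinite order at $0$, and satisfy $ab=0$. Moreover:

$(*)$ In every neighborhood of $0$, each of $a$ and $b$ takes both a nonzero real value and a nonzero purely imaginary value.

Let $w$ be as in Lemma 3.1. Let $g_0$ equal $|dy|^2+e^{2w}h_{b(y)}$ on $\{|y|\le1\}$ and $g_*$ elsewhere. This metric is $T$-invariant, and since $ab=0$ it satisfies the hypothesis of Theorem 2.2. On $\{|y|\le1\}$ the resulting isospectral metrics are
$$\tag{4}g^\pm=|dy|^2+e^{2w}h_{\zeta^\pm+b}.$$

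3.3 PROPOSITION. *If $\varepsilon$ is sufficiently small, then no neighborhood of a point of $O$ in $(M,g^+)$ is isometric to an open subset of $(M,g^-)$.*

*Proof.* The function $\mathrm{scal}^{g^\pm}-\mathrm{scal}^{g_1}$ is supported in $\{|y|\le1\}$ and depends smoothly on $(\varepsilon,y,u)$. It vanishes for $\varepsilon=0$, and it vanishes to infinite order at $y=0$. Its absolute value is therefore at most $C\varepsilon|y|^2$ for $\varepsilon\le1$, with $C$ independent of $\varepsilon$. Take $\varepsilon\le1$ with $C\varepsilon<4$. By Lemma 3.1, both $\mathrm{scal}^{g^+}$ and $\mathrm{scal}^{g^-}$ then take the value $s_0$ precisely on $O$.

Suppose that $\Phi$ is an isometry from a neighborhood $V$ of $p\in O$ in $(M,g^+)$ onto an open subset of $(M,g^-)$. Then $\Phi(V\cap O)=\Phi(V)\cap O$. For both metrics (4), the Koszul formula shows that the curves $s\mapsto(sv,u)$ with $v\in\mathbb R^d$ are geodesics normal to $O$. It also shows that the fields $\partial/\partial y_\nu$ form an orthonormal frame of the normal bundle of $O$ which is parallel for the normal connection. Since $\Phi$ preserves the normal connection and commutes with the exponential maps, it has the form
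$$\Phi(y,u)=(Ay,\phi(u))$$
near $p$. Here $A\in\mathrm O(d)$ is constant, and $\phi$ is a local isometry of $(T,h_0)$. As $a$, $b$, and $w$ are radial, we conclude that
$$\tag{5}\phi^*h_{\zeta^-(y,\cdot)+b(y)}=h_{\zeta^+(y,\cdot)+b(y)}$$
on a fixed open subset of $T$, for all small $y$. Note that $h_\zeta$ determines $\zeta$. There are constants $c,\gamma\in\mathbb C$ with $|\gamma|=1$ for which one of the following two cases holds.

First suppose that $\phi(u)=\gamma\bar u+c$. Then $\phi^*h_\zeta=h_{\gamma^2\,\overline{\zeta\circ\phi}}$. At points where $b(y)\ne0$ we have $\zeta^\pm=0$, so (5) gives $\gamma^2\,\overline{b(y)}=b(y)$. By $(*)$ this implies both $\gamma^2=1$ and $\gamma^2=-1$, which is absurd.

Now suppose that $\phi(u)=\gamma u+c$. Then $\phi^*h_\zeta=h_{\bar\gamma^2\,\zeta\circ\phi}$, and the points where $b(y)\ne0$ show that $\gamma=\pm1$. At points where $a(y)\ne0$, equation (5) becomes
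$$\overline{a(y)}\,e^{-i(\gamma\theta+\mathrm{Re}\,c)}=a(y)\,e^{i\theta}$$
for all $\theta$ in an interval. Hence $\gamma=-1$ and $e^{-i\,\mathrm{Re}\,c}\,\overline{a(y)}=a(y)$. This again contradicts $(*)$. □

Theorem 2.2 and Proposition 3.3 prove part (A) of the Main Theorem. For $S^n\subset\mathbb C^2\oplus\mathbb R^{n-3}$ and $B^{n+1}$, with $n\ge3$, use the standard action of $T$ on $\mathbb C^2$. The construction changes the initial invariant metric only inside the tube, which may be as thin as we like.

3.4 *Remark.* In these examples the failure of local isometry is concentrated on $O$. Near any other point, either the identity or the reflection $t\mapsto-t$ is a local isometry from $g^+$ to $g^-$. Proposition 3.3 says that no such identification exists across $O$. In the families constructed next, even the range of the scalar curvature changes.

## 4. Continuous families

Identify $K:=\mathrm{SU}(2)$ with the unit sphere in the quaternions $\mathbb H$, and let $e_0=1,e_1,e_2,e_3$ be the standard orthonormal basis of $\mathbb H$. In this section $M$ is closed and connected, $K\times T$ acts smoothly on $M$, and $g_0$ is an invariant metric. Let $Z_1,Z_2$ be the vector fields which generate the action of $T$.

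4.1 *Definition.* Let $\Lambda:\mathbb H\to\Omega^1(M)$ be a real linear map such that each $\Lambda(v)$ is $T$-invariant, vanishes on $Z_1$ and $Z_2$, and satisfies
$$\tag{6}\kappa^*\Lambda(v)=\Lambda(\bar\kappa v)\qquad\text{for all }\kappa\in K .$$
For a purely imaginary unit quaternion $q$ put $\lambda_1:=\Lambda(1)$ and $\lambda_2:=\Lambda(q)$. Following [Sch3, 1.5], define
$$\Psi Y:=Y+\lambda_1(Y)Z_1+\lambda_2(Y)Z_2,\qquad g_q(Y,Y'):=g_0(\Psi Y,\Psi Y').$$
Since $(\Psi-\mathrm{Id})^2=0$, the tensor $g_q$ is a $T$-invariant metric with the same volume element as $g_0$.

The next statement follows from [Sch3, Theorem 1.6]; we include the short direct proof.

4.2 PROPOSITION. *The metrics $g_q$ are pairwise isospectral.*

*Proof.* For $f\in\mathcal H_\mu$ we have $Z_\nu f=i\mu_\nu f$. Therefore
$$|df|_{g_q}=|df\circ\Psi^{-1}|_{g_0}=\big|df-if\,\Lambda(\mu_1+\mu_2q)\big|_{g_0}.$$
Let $q'$ be another purely imaginary unit quaternion. Then $\mu_1+\mu_2q$ and $\mu_1+\mu_2q'$ have the same norm, so there is $\kappa_\mu\in K$ with $\bar\kappa_\mu(\mu_1+\mu_2q)=\mu_1+\mu_2q'$. The map $\kappa_\mu$ is an isometry of $g_0$ which commutes with $T$. Hence $\kappa_\mu^*$ is a bijection of $\mathcal H_\mu$ preserving the $L^2$-norm, and (6) gives $E_{g_{q'}}(\kappa_\mu^*f)=E_{g_q}(f)$.

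The spaces $\mathcal H_\mu$ are mutually orthogonal for the $L^2$-product and for both energy forms. Thus $U:=\bigoplus_\mu\kappa_\mu^*$ satisfies the hypotheses of Proposition 1.3. □

4.3 LEMMA. *Suppose that an invariant open subset of $M$ has the form $B\times T$, and that on it $g_0=g_B+\rho_1\,d\theta^2+\rho_2\,dt^2$ with functions $\rho_1,\rho_2$ on $B$. Then on this subset*
$$\mathrm{scal}^{g_q}=\mathrm{scal}^{g_0}-\tfrac12\big(\rho_1|d\lambda_1|^2+\rho_2|d\lambda_2|^2\big).$$
*Here the $\lambda_\nu$ are regarded as forms on $(B,g_B)$, and the wedge product of two orthonormal covectors has norm one.*

*Proof.* For both $g_0$ and $g_q$, the projection to $(B,g_B)$ is a Riemannian submersion with flat fibers. By O'Neill's formula [Be, 9.37], the scalar curvature is that of $g_B$, minus the squared norm of the integrability tensor $\mathcal A$, plus terms formed from the second fundamental form of the fibers. These last terms depend only on $g_B$, $\rho_1$, and $\rho_2$. For $g_0$ we have $\mathcal A=0$. For $g_q$ we have $\mathcal A_YY'=-\frac12\sum_\nu d\lambda_\nu(Y,Y')Z_\nu$ on horizontal vectors, whence $|\mathcal A|^2=\frac12\sum_\nu\rho_\nu|d\lambda_\nu|^2$. □

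4.4 *Notation.* Let $\sigma_1,\sigma_2,\sigma_3$ be the left invariant $1$-forms on $K$ dual to the vector fields $x\mapsto xe_\nu$. They are orthonormal for the round metric, and $d\sigma_1=-2\sigma_2\wedge\sigma_3$. For $\tau\in[0,\pi/2]$ put
$$q_\tau:=\cos\tau\,e_1+\sin\tau\,e_2,\qquad g_\tau:=g_{q_\tau}.$$
(The background metric $g_0$ is not meant to be the member $\tau=0$ of this family.) For $\alpha,\beta\in\mathbb R$ and $\xi=\sum\xi_\nu e_\nu\in\mathbb H$, put
$$P_{\alpha,\beta}(\xi):=\alpha\xi_0^2+\beta(\xi_2^2+\xi_3^2).$$

4.5 LEMMA. (i) *Let $\chi$ be a smooth function on a Riemannian manifold $N$, and let $v\in\mathbb H$. On the Riemannian product $N\times K$, the form $\lambda:=\chi\,\langle v,x\rangle\,\sigma_1$ satisfies*
$$|d\lambda|^2=P_{\alpha,\beta}(\bar xv),\qquad\text{where }\alpha=4\chi^2+|d\chi|^2,\quad\beta=\chi^2 .$$

(ii) *For $\xi\in K$ and $q=q_\tau$,*
$$P_{\alpha,\beta}(\xi)+P_{\alpha,\beta}(\xi q)=\tfrac12\big(\alpha+2\beta+\langle\xi q\bar\xi,W\rangle\big),$$
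*where $W:=(\alpha-2\beta)\cos\tau\,e_1+\alpha\sin\tau\,e_2$.*

*Proof.* (i) Let $\ell_\nu:=\langle v,xe_\nu\rangle=\langle\bar xv,e_\nu\rangle$. Then $d\ell_0=\ell_1\sigma_1+\ell_2\sigma_2+\ell_3\sigma_3$, and so
$$d\lambda=\ell_0\,d\chi\wedge\sigma_1+\chi\,\big(\ell_2\,\sigma_2\wedge\sigma_1+\ell_3\,\sigma_3\wedge\sigma_1-2\ell_0\,\sigma_2\wedge\sigma_3\big).$$
The four terms are mutually orthogonal, which gives the claim.

(ii) For every $c\in K$ we have
$$\langle\xi,c\rangle^2+\langle\xi q,c\rangle^2=\tfrac12\big(1+\langle\xi q\bar\xi,cq\bar c\rangle\big).$$
Indeed, replacing $\xi$ by $\bar c\,\xi$ reduces this to the case $c=1$, where both sides equal $\xi_0^2+\langle\xi,q\rangle^2$. Now write
$$P_{\alpha,\beta}(\xi)=\beta|\xi|^2+(\alpha-\beta)\langle\xi,1\rangle^2-\beta\langle\xi,e_1\rangle^2$$
and apply the identity with $c=1$ and $c=e_1$. Since $e_1q\bar e_1=\cos\tau\,e_1-\sin\tau\,e_2$, we have $(\alpha-\beta)q-\beta e_1q\bar e_1=W$, and the formula follows. □

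4.6 THEOREM. *If the action of $K\times T$ on $M$ has a free orbit, then $g_0$ and $\Lambda$ can be chosen so that $\min\mathrm{scal}^{g_\tau}$ is strictly decreasing in $\tau\in[0,\pi/2]$.*

*Proof.* Take a tube $D\times K\times T$ as in 1.4; here $D$ is a point if $\dim M=5$. Choose $g_0$ so that on $\{|y|\le1\}$ it is the product of $|dy|^2$, the round metric on $K$, and $d\theta^2+dt^2$. Let $\chi\ge0$ be a nonzero smooth function on $D$ with compact support in $\{|y|<1\}$. For $\varepsilon>0$ define
$$\Lambda(v):=\varepsilon\,\chi(y)\,\langle v,x\rangle\,\sigma_1$$
on the tube, and extend it by zero. This satisfies the conditions in 4.1. By Lemmas 4.3 and 4.5(i), on $\{|y|\le1\}$ we have
$$\mathrm{scal}^{g_\tau}=6-\tfrac{\varepsilon^2}2\big(P_{\alpha,\beta}(\bar x)+P_{\alpha,\beta}(\bar xq_\tau)\big),$$
with $\alpha=4\chi^2+|d\chi|^2$ and $\beta=\chi^2$.

As $\xi$ runs through $K$, the point $\xi q_\tau\bar\xi$ runs through all purely imaginary unit quaternions. By Lemma 4.5(ii), the minimum of $\mathrm{scal}^{g_\tau}$ on $\{|y|\le1\}$ is therefore $6-\frac{\varepsilon^2}4\,m(\tau)$, where
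$$m(\tau):=\max_{|y|\le1}\Big(\alpha+2\beta+\sqrt{\alpha^2-4\beta(\alpha-\beta)\cos^2\tau}\,\Big).$$
At a zero of $\chi$ we also have $d\chi=0$, so the expression in parentheses vanishes. At all other points $\alpha>\beta>0$, so the expression is positive and strictly increasing in $\tau$. The maximum is always attained at a point of the second kind. Hence $m$ is positive and strictly increasing.

Choose $\varepsilon$ so large that $6-\frac{\varepsilon^2}4\,m(0)$ is smaller than the minimal scalar curvature of the background metric. Since $g_\tau$ agrees with the background metric off the support of $\chi$, we obtain $\min_M\mathrm{scal}^{g_\tau}=6-\frac{\varepsilon^2}4\,m(\tau)$ for all $\tau$. □

Locally isometric closed manifolds have the same minimal scalar curvature. Thus Proposition 4.2 and Theorem 4.6 prove the last assertion of part (B).

## 5. Lie groups and the manifold $S^3\times S^3$

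The following lemma completes the proof of the Main Theorem: on $X\times S$, let the group act on the second factor only.

5.1 LEMMA. *Every compact, simply connected Lie group $S$ of rank at least two admits a smooth action of $K\times T$ with a free orbit.*

*Proof.* Since $S$ is simply connected, the simple coroots form a basis of its unit lattice. The subgroup of rank two associated with any two simple roots is therefore simply connected. It is isomorphic to $\mathrm{SU}(2)\times\mathrm{SU}(2)$, $\mathrm{SU}(3)$, $\mathrm{Sp}(2)$, or $G_2$. As $\mathrm{Sp}(2)\supset\mathrm{SU}(2)\times\mathrm{SU}(2)$ and $G_2\supset\mathrm{SU}(3)$, only two cases have to be considered.

Suppose that $\mathrm{SU}(3)\subset S$. Let $K\subset\mathrm{SU}(3)$ be the stabilizer of a unit vector $\eta\in\mathbb C^3$, and let $T$ be the diagonal torus of $\mathrm{SU}(3)$. Let them act on $S$ by $(\kappa,z)\cdot s:=\kappa sz^{-1}$. Choose $s\in\mathrm{SU}(3)$ such that no coordinate of $s^{-1}\eta$ vanishes. If $(\kappa,z)$ fixes $s$, then $z=s^{-1}\kappa s$ fixes $s^{-1}\eta$. This forces $z=1$ and $\kappa=1$.

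Suppose that $K\times K'\subset S$, where $K'$ is a second copy of the unit quaternions. Let $C\subset K'$ be the circle generated by $e_1$, and let $T:=C\times C$. Define an action on $S$ by
$$(\kappa,z_1,z_2)\cdot s:=\kappa z_1sz_2^{-1}.$$
If this element fixes $s=(1+e_2)/\sqrt2\in K'$, then $\kappa=1$ and $z_1=z_2=\bar z_2$. The isotropy group of $s$ is thus the subgroup $\Gamma=\{\pm(1,1)\}$ of $T$, and the principal isotropy group is either trivial or equal to $\Gamma$. In the first case we are done. In the second case the central subgroup $\Gamma$ fixes a dense set and hence acts trivially. We then replace $T$ by the torus $T/\Gamma$. □

On $S^3\times S^3$, neither a cutoff function nor a large parameter is needed to obtain nontrivial families.

5.2 *Example.* Let $M=K\times S^3\subset\mathbb H\times\mathbb C^2$, with points $(x,z_1,z_2)$ and with the standard product metric as background metric. Let $K$ act on the first factor by left multiplication, and let $T$ rotate $z_1$ and $z_2$. For any $\varepsilon>0$ put $\Lambda(v):=\varepsilon\langle v,x\rangle\sigma_1$. The metrics $g_\tau$ are real analytic and pairwise isospectral, and they converge smoothly to the standard metric as $\varepsilon\to0$.

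Write $P_1:=P_{4,1}(\bar x)$ and $P_2:=P_{4,1}(\bar xq_\tau)$. Applying Lemmas 4.3 and 4.5(i) on the dense set where $z_1z_2\ne0$, we obtain
$$\tag{7}\mathrm{scal}^{g_\tau}=12-\tfrac{\varepsilon^2}2\big(|z_1|^2P_1+|z_2|^2P_2\big).$$
By Lemma 4.5(ii),
$$\tag{8}P_1+P_2=3+\tfrac12\langle\bar xq_\tau x,W\rangle,\qquad|W|^2=4+12\sin^2\tau .$$

*The metrics $g_\tau$ are pairwise not locally isometric.* Denote mean values by square brackets; the volume element does not depend on $\tau$. The means of $P_\nu$ and $P_\nu^2$ are independent of $\tau$, since right multiplication by $q_\tau$ preserves the measure on $K$. Moreover, $[|z_\nu|^4]=\frac13$ and $[|z_1z_2|^2]=\frac16$, so that
$$\big[(|z_1|^2P_1+|z_2|^2P_2)^2\big]=\tfrac16\big([P_1^2]+[P_2^2]+[(P_1+P_2)^2]\big).$$
The point $\bar xq_\tau x$ is uniformly distributed on the sphere of purely imaginary unit quaternions. Hence (8) gives $[(P_1+P_2)^2]=9+|W|^2/12$, and (7) yields
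$$\big[(\mathrm{scal}^{g_\tau})^2\big]=\mathrm{const}+\tfrac{\varepsilon^4}{24}\sin^2\tau .$$
So the $g_\tau$ are pairwise nonisometric. An isometry between connected open subsets of complete, simply connected, real analytic Riemannian manifolds extends to a global isometry [KN, Chapter VI, Corollary 6.4]. Therefore no two of these metrics have isometric nonempty open subsets.

*The set of critical values of the scalar curvature changes.* By (8), the set of $x\in K$ at which $P_1+P_2$ is maximal is a circle. The substitution $\bar x\mapsto\bar xq_\tau$ preserves this circle and interchanges $P_1$ and $P_2$. Hence the circle contains a point $x$ with $P_1=P_2$. By (7), every $(x,z_1,z_2)$ with this $x$ and with $|z_1|=|z_2|$ is a critical point of the scalar curvature. The critical value is
$$12-\tfrac{\varepsilon^2}4\Big(3+\sqrt{1+3\sin^2\tau}\Big),$$
which is strictly decreasing in $\tau$. A real analytic function on a closed manifold has only finitely many critical values. Consequently, the set of critical values is not constant on any interval of parameters.

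5.3 *Final Remarks.* (i) The only simply connected closed manifold of positive dimension less than three is $S^2$. Part (A) thus leaves only $S^2$ undecided as far as the least dimension of simply connected isospectral pairs is concerned. Our construction does not apply there.

(ii) Theorem 2.2 produces pairs, not deformations. We do not know whether nontrivial continuous isospectral families exist on simply connected closed manifolds of dimension at most five, or on $S^6$.
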